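# THE FINITE RANGE ASYMMETRIC EXCLUSION PROCESS WITH ARBITRARY SHOCKS

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider a one dimensional exclusion process with irreducible finite range jump rates of nonzero mean, started from a product measure with an arbitrary measurable density profile. Near any macroscopic point, in the scale $\varepsilon^{-1/2}$, the process converges to a mixture of Bernoulli measures. The density in the mixture is the maximizer of a Brownian motion with drift over the characteristics that reach the point. Ferrari, Fontes and Vares proved this for totally asymmetric nearest neighbor jumps and an increasing step profile. We also show that a shock is microscopically sharp, uniformly in time, for all these rates. The main tool is a quantitative hydrodynamic limit: from every initial configuration, the height function at time $t$ is given by the Hopf–Lax formula up to an error $t^{4/9+o(1)}$.

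## §1. Introduction and results.

Under Euler scaling, the density of a one dimensional asymmetric exclusion process follows the entropy solution of
$$\partial_t\rho+\gamma\,\partial_r(\rho(1-\rho))=0,\tag{1.1}$$
where $\gamma$ is the mean of the jump rates (Rezakhanlou (1991)). Near a continuity point of the solution one sees the Bernoulli product measure $\nu_\rho$ with the local density (Bahadoran and Mountford (2006)). We ask what one sees at the other points.

For nearest neighbor jumps, Ferrari, Kipnis and Saada (1991) and Ferrari (1992) showed that a single shock is microscopically sharp. Ferrari and Fontes (1994) proved that its position has Gaussian fluctuations. Ferrari, Fontes and Vares (2000), abbreviated [FFV], treated the meeting point of $n$ shocks for the totally asymmetric process (TASEP) with an increasing step profile. They found a mixture of $n+1$ Bernoulli measures.

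Later, Seppäläinen (2002) for Hammersley's process and Rezakhanlou (2002) for TASEP described height fluctuations for general profiles by an extremum over Hopf–Lax optimizers. Formula (1.5) below is of their type. Belitsky and Schütz (2002) studied several shocks at special densities, and P. L. Ferrari and Nejjar (2020) studied merging shocks for deterministic data. Aggarwal, Corwin and Hegde (2024) obtained the KPZ limit for general data. All the exclusion processes in these works have nearest neighbor jumps.

With longer jumps, particles overtake each other, the order of height functions is not preserved, and no exact variational formula is available. Bramson and Mountford (2002) constructed the stationary shock between densities $0$ and $1$. Gonçalves (2008) and Quastel and Valkó (2008) studied equilibrium fluctuations. Dauvergne and Zhang (2024) treat KPZ limits in a regime perturbative around TASEP. To our knowledge, for general finite range rates and densities, neither the sharpness of a single shock nor its fluctuations were known.

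We consider the generator
$$\mathcal Lf(\eta)=\sum_{x,z\in\mathbb Z}p(z)\eta(x)(1-\eta(x+z))\big(f(\eta^{x,x+z})-f(\eta)\big),\tag{1.2}$$
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. We assume:

- $p(z)=0$ for $|z|>K$;
- for each $x\ne0$, either $x$ or $-x$ is a sum of jumps of positive rate;
- $\gamma=\sum_z zp(z)\neq0$.

After a reflection and a change of time, $\gamma=1$. We write $S_t$ for the semigroup and $\theta_x$ for the shift.

The height function satisfies $h_0(0)=0$ and $h_t(x)-h_t(x-1)=\eta_t(x)$. The value $h_t(x)$ decreases by one when a particle crosses the bond $(x,x+1)$ to the right, and increases by one when a particle crosses it to the left. We interpolate linearly in $x$. For a function $u$ with slopes in $[0,1]$, the Hopf–Lax operator is
$$Q_tu(r)=\max_{y\in\mathbb R}\Big\{u(y)-\frac{(t-r+y)^2}{4t}\Big\}=\max_{0\le\rho\le1}\big\{u(r-(1-2\rho)t)-\rho^2t\big\}.\tag{1.3}$$

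Let $\varrho:\mathbb R\to[0,1]$ be measurable and put $u_0(y)=\int_0^y\varrho$. Then $\partial_rQ_tu_0$ is the entropy solution of (1.1). The initial laws $\mu^\varepsilon$ are product measures such that, for every $A$,
$$\sum_{|x|\le A/\varepsilon}\Big|\mu^\varepsilon(\eta(x)=1)-\varepsilon^{-1}\int_{\varepsilon(x-1)}^{\varepsilon x}\varrho\,\Big|=o(\varepsilon^{-1/2}).\tag{1.4}$$
If $\varrho$ has locally bounded variation, the marginals $\varrho(\varepsilon x)$ used in [FFV] satisfy (1.4).

Fix $r\in\mathbb R$ and $t>0$. Put $y_\rho=r-(1-2\rho)t$, and let $\mathcal R\subset[0,1]$ be the compact set of maximizers $\rho$ in (1.3) for $u=u_0$. Let $\Gamma(y)=\int_0^y\varrho(1-\varrho)$, and let $B$ be a two-sided Brownian motion composed with $\Gamma$. Define
$$\Xi(a,b)=\max_{\rho\in\mathcal R}\big\{B(y_\rho)+\rho a-\rho(1-\rho)b\big\}.\tag{1.5}$$
Write $\rho^*(a)$ for the maximizer when $b=0$, provided it is unique. By convexity of $\Xi(\cdot,0)$, it is unique outside a countable set of $a$.

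**Theorem 1.1.** *Let $a\in\mathbb R$. If $a=0$, assume that $\Gamma(y_\rho)<\Gamma(y_{\rho'})$ for all $\rho<\rho'$ in $\mathcal R$. Then $\rho^*(a)$ is almost surely well defined and, weakly as $\varepsilon\to0$,*
$$\mu^\varepsilon S_{t\varepsilon^{-1}}\theta_{[r\varepsilon^{-1}+a\varepsilon^{-1/2}]}\longrightarrow E\,\nu_{\rho^*(a)}.\tag{1.6}$$

The condition at $a=0$ is automatic when $0<\varrho<1$. It cannot be omitted: TASEP with the left half-line empty and the right half-line full never moves.

For the profiles of [FFV], (1.6) is their formula, now valid for all the rates above (Remark 3.3). Other profiles give continuous mixtures. For instance, take $\varrho(y)=(1+y)/2$ on $[-1,1]$ and $(r,t)=(0,1)$. Then $\mathcal R=[0,1]$, and $3\rho^*(0)^2-2\rho^*(0)^3$ has the arcsine law.

Next we describe the fields seen from $(r,t)$. For a local function $f$, let
$$H_\varepsilon(a,b)=\varepsilon^{1/2}\big\{h_{t\varepsilon^{-1}+b\varepsilon^{-1/2}}(r\varepsilon^{-1}+a\varepsilon^{-1/2})-\varepsilon^{-1}Q_tu_0(r)\big\},$$
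$$\Lambda_\varepsilon(da)=\varepsilon^{1/2}\sum_xf(\theta_{x+[r/\varepsilon]}\eta_{t/\varepsilon})\,\delta_{\varepsilon^{1/2}x}(da).$$

**Theorem 1.2.** *The pair $(H_\varepsilon,\Lambda_\varepsilon)$ converges in law to $(\Xi,\ \nu_{\rho^*(a)}(f)\,da)$, for locally uniform convergence in the first coordinate and vague convergence in the second.*

The last result concerns the width of a shock. Let $0\le\rho^-<\rho^+\le1$ and $U_*(y)=\max(\rho^-y,\rho^+y)$. Start from the product measure with density $\rho^-$ on $x\le0$ and $\rho^+$ on $x>0$. Let $X_t$ be the leftmost minimizer of $h_t(y)-\frac12(\rho^-+\rho^+)y$.

**Theorem 1.3.** *For every $k$ there is $C$ such that, for all $t\ge0$ and $L\ge1$, with probability at least $1-CL^{-k}$,*
$$|h_t(X_t+y)-h_t(X_t)-U_*(y)|\le C|y|^{4/5}\quad\text{for all }|y|\ge L.\tag{1.7}$$
*Moreover, $t^{-1/2}(X_t-(1-\rho^--\rho^+)t)$ converges in law to a centered Gaussian variable with variance $\{\rho^-(1-\rho^-)+\rho^+(1-\rho^+)\}/(\rho^+-\rho^-)$.*

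All three theorems come from Theorem 2.1, which compares $h_t$ with $Q_th_0$ for an arbitrary initial configuration. Its error is smaller than the initial fluctuations, and this gives (1.5). Since it is uniform in the configuration, it can be applied again on shorter and shorter time scales, which gives the microscopic statements.

Several ingredients have precedents. The control of crossings by annihilations goes back to Bramson and Mountford (2002), and Dauvergne and Zhang (2024) also prove an approximate monotonicity of heights. The Dirichlet form estimate in Lemma 2.4 follows ideas of Gonçalves and Jara (2014) and Jara and Menezes (2018). The comparison with parabolas is modeled on monotone schemes (Barles and Souganidis (1991)), and the descent in scales on large scale regularity theory (Armstrong and Smart (2016)).

## §2. Discrepancies and barriers.

All processes are built from the same independent Poisson arrows $x\to x+z$ of rate $p(z)$. This coupling preserves the sitewise order of configurations. In this section height functions may carry an arbitrary additive constant.

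An event holds *with overwhelming probability* (w.o.p.) in $\tau$ if it fails with probability at most $C_k\tau^{-k}$ for every $k$. In this section constants depend only on $p$, $k$ and fixed exponents, and never on configurations or densities. Polynomially many such events may be intersected.

Fix $\alpha\in(0,1/100)$. Counting arrows shows that w.o.p.
$$|h_{s'}(x)-h_s(x)|\le C(s'-s)+\tau^\alpha,\qquad 0\le s\le s'\le\tau,\quad |x|\le\tau^3.\tag{2.1}$$
It therefore suffices to prove height estimates on a unit space-time grid.

**Theorem 2.1.** *Let $\beta>4/9$. Uniformly in the initial configuration, w.o.p. in $T$,*
$$|h_t(x)-Q_th_0(x)|\le T^\beta\qquad\text{for all }0\le t\le T,\ |x|\le T^2.$$

We first prove an approximate maximum principle. We then show that a small perturbation of $\nu_\rho$ is carried along the characteristics, and use such perturbations as barriers.

Couple two processes $\eta,\zeta$ and put $g=h^\eta-h^\zeta$. A site $x$ with $\eta(x)\ne\zeta(x)$ is a *discrepancy*. Its *sign* is $\eta(x)-\zeta(x)$ and its *level* is $\max(g(x-1),g(x))$. An arrow can move one discrepancy between its endpoints, or annihilate two opposite discrepancies at its endpoints. Discrepancies are never created. The *span* of an arrow is the closed interval between its endpoints.

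**Lemma 2.2.** *Fix $L\ge K$, and call a discrepancy exposed if one of the opposite sign lies within distance $L$. Using extra randomness, the discrepancies can be labelled in an adapted way so that:*

*(i) A label moves or changes level only when an arrow spans its position. If it is not exposed, it moves by at most $K$ and keeps its level. In all cases both changes are at most $C(L)$.*

*(ii) A label that is exposed at a stopping time is removed within one unit of time with conditional probability at least $c(L)>0$.*

**Proof:** Choose $K_1\ge L$ such that any two sites within distance $L$ are joined, in one direction or the other, by a self-avoiding path of allowed jumps staying within $K_1$ of both.

At an arrow without annihilation, reassign the labels of each sign in its span so as to preserve their order. At an annihilation, do the following for each of the two sites. Choose uniformly a label of the same sign within distance $2K_1$ of that site, and remove it. If it was not the label at that site, the latter takes its place.

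If a span contains only one sign, $g$ is monotone across it with unchanged end values, so the levels are preserved. The rest of (i) holds because $g$ is 1-Lipschitz.

For (ii), take a path as above between the label and an opposite discrepancy. It contains a subpath with opposite discrepancies at its ends and none inside. Arrows along this subpath can arrange that the doubly empty interior sites precede the doubly occupied ones. Further arrows move the first discrepancy forward through the empty sites and the last one backward through the occupied sites. One more arrow annihilates them.

With probability bounded below, this bounded sequence of arrows occurs in one unit of time, and no other arrow meets the $K_1$-neighborhood of the label's starting position. The label stays in that neighborhood, so it is chosen for removal with probability at least $1/(4K_1+1)$. $\square$

**Lemma 2.3.** *Let $|v|\le1$ and $1\le R\le\tau^{3/2}$. W.o.p. the following holds. If $g_0\le0$ on $[-R,R]$ and $g_s(vs\pm R)\le0$ for all $s\le\tau$, then*
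$$g_s(vs+y)\le2\tau^\alpha\qquad\text{for all }s\le\tau,\ |y|\le R.$$
*One of the two lateral conditions may be replaced by the condition that $g_0\le0$ on the whole half-line on that side.*

**Proof:** Take $L=K$. Mark the first exposure time of a label, then the first one at least one unit later, and so on. By (ii), the number of marks has a geometric tail. By (i), the level changes only in the unit intervals following the marks, at arrows that arrive at bounded rate. Hence, w.o.p., every label starting in $[-2\tau^2,2\tau^2]$ changes level by at most $\tau^\alpha$ up to time $\tau$, and no other label enters $[-\tau^2,\tau^2]$.

Suppose that $g_s(vs+y)>2\tau^\alpha$. Between this point and a lateral boundary where $g\le0$, there is a label of level larger than $2\tau^\alpha$. At all earlier times its level exceeds $\tau^\alpha$. It therefore stays at distance at least $\tau^\alpha-1$ from each lateral boundary where $g\le0$, and its bounded jumps cannot cross such a boundary. So it started in the region where $g_0\le0$, a contradiction. $\square$

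For the next two lemmas, $\tau$ is large, $\rho\in[0,1]$, $v=1-2\rho$ and $\kappa=\tau^{-9/8}$.

**Lemma 2.4.** *Let $\tau^{3/4+\alpha}\le R\le\tau^{11/10}$ and $\delta=16\kappa R$. Let $\zeta_0$ have a product law with marginals $\pi(x)$ satisfying $|\pi(x)-\rho|\le\delta$, and let $h_0^\zeta(0)$ be deterministic. Assume that either $\min(\rho,1-\rho)<\delta$, or $\pi(x)=\rho$ for $|x|>2R$. Then w.o.p.*
$$|h^\zeta_s(vs+y)-Eh_0^\zeta(y)+\rho^2s|\le C\tau^{-\alpha/2}\delta R\qquad\text{for all }s\le\tau,\ |y|\le R.$$

**Proof:** Fix $y$ and the final time $s$. Put
$$w=R\tau^{-\alpha/2},\qquad \ell=\lceil\sqrt\tau\rceil,\qquad m=\tau^{\alpha/8},\qquad \omega=\zeta-\rho.$$
We shall use
$$m\le\delta\sqrt w,\qquad \delta\tau=16R\tau^{-1/8},\qquad \tau^{3/4}\le R\tau^{-\alpha},\qquad \delta R\ge\tau^{3/8}.\tag{2.2}$$

*Step 1: comparison with equilibrium.* Couple $\zeta$ with stationary processes $\sigma,\sigma^-,\sigma^+$ of densities $\rho$, $(\rho-\delta)\vee0$, $(\rho+\delta)\wedge1$. We do this so that both $\zeta$ and $\sigma$ lie between $\sigma^-$ and $\sigma^+$.

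W.o.p., at all times up to $\tau$ and in every interval $I\subset[-\tau^2,\tau^2]$, the particle number of each stationary process is within $m\sqrt{|I|}$ of its mean. At a fixed time this is Hoeffding's inequality. It extends to all times because a violation persists for a time $\tau^{-3}$ with probability at least $1/2$. On this event,
$$\Big|\sum_I\omega\Big|+\sum_I|\zeta-\sigma|\le C\big(\delta|I|+m\sqrt{|I|}\big).\tag{2.3}$$
By summation by parts, the bounds on $\sum_I\omega$ and $\sum_I(\sigma-\rho)$ extend to weights whose supremum and total variation are bounded.

*Step 2: the smoothed height.* Let $\varphi$ be a smooth even probability density on $[-1,1]$. Define
$$\phi_s(x)=\int_{x-1/2}^{x+1/2}w^{-1}\varphi\Big(\frac{x'-y-vs}{w}\Big)dx',\qquad F_s=\sum_x\phi_s(x)h^\zeta_s(x).$$
By (2.3), $|F_s-h_s^\zeta(vs+y)|\le C\delta w$. Also $|h_0^\zeta(y)-Eh^\zeta_0(y)|\le m\sqrt R$ w.o.p. Both errors are within the claimed bound.

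Let $c_z=z(p(z)-p(-z))$, so that $\sum_{z=1}^Kc_z=1$. Let $q_z=\sum_x\phi_s(x)\omega(x)\omega(x+z)$. Summation by parts and the estimate $|\phi_s(x+1)-\phi_s(x)|\le Cw^{-2}$ give
$$\sum_x\partial_s\phi_s(x)\,h^\zeta(x)=v\rho+v\sum_x\phi_s(x)\omega(x)+O(w^{-1}),$$
$$\sum_x\phi_s(x)\,\mathcal Lh^\zeta(x)=-\rho(1-\rho)-v\sum_x\phi_s(x)\omega(x)+\sum_zc_zq_z+O(w^{-1}).$$
The linear terms cancel, and
$$F_s-F_0=-\rho^2s+\sum_zc_z\int_0^sq_z\,ds'+O(\tau/w)+\mathcal M_s.$$
The martingale $\mathcal M$ has jumps $O(1/w)$ at rate $O(w)$. So the last two terms are $O(\tau^{1/4})$ w.o.p. By (2.2), it remains to show that w.o.p., for $q=q_z$,
$$\Big|\int_0^sq\,ds'\Big|\le C\tau^{\alpha/4}\,\delta\,(\delta\tau+m\tau^{3/4}).\tag{2.4}$$

*Step 3: extreme densities.* If $\rho<\delta$, then
$$|q|\le\sum_x\phi_s(x)(\sigma^+(x)+\rho)(\sigma^+(x+z)+\rho).$$
Since $\delta^2w\ge1$, Rosenthal's inequality bounds the $L^k$ norm of the right side by $C_k\delta^2$. Minkowski's inequality in time and Markov's inequality give $\int_0^s|q|\le m\delta^2\tau$ w.o.p., which implies (2.4). The case $1-\rho<\delta$ is the same with holes.

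From now on $\min(\rho,1-\rho)\ge\delta$, so $\chi:=\rho(1-\rho)\ge\delta/2$. For functions $\omega_1,\omega_2$ on $\mathbb Z$ set
$$\bar q(\omega_1,\omega_2)=\frac1\ell\sum_x\sum_{i=0}^{\ell-1}\phi_s(x)\,\omega_1(x)\,\omega_2(x+z+i).$$
Write $q=\bar q(\omega,\omega)+V$.

*Step 4: the block term.* Put $\omega'=\sigma-\rho$ and $\xi=\zeta-\sigma$. Then
$$\bar q(\omega,\omega)=\bar q(\omega',\omega')+\bar q(\xi,\omega)+\bar q(\omega',\xi).$$
In each of the last two terms, fix the site of $\xi$ and perform the sum of length $\ell$ first. By Step 1, both terms are at most $C\delta(\delta+m\ell^{-1/2})$ in absolute value.

The first term is a sum of martingale differences when $x$ is read from right to left. By Burkholder's inequality its $L^k$ norm is at most $C_k(w\ell)^{-1/2}$. Its time integral is thus w.o.p. at most $m\tau(w\ell)^{-1/2}\le\delta\tau^{3/4}$ in absolute value. So $\bar q(\omega,\omega)$ satisfies (2.4).

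*Step 5: the gradient term.* Telescoping gives $V=\sum_x(\zeta(x)-\zeta(x+1))G_x$, where
$$G_x=\sum_{i=0}^{\ell-2}\Big(1-\frac{i+1}\ell\Big)\phi_s(x-z-i)\,\omega(x-z-i)$$
depends only on sites to the left of $x$.

Each nearest neighbor exchange is a product of boundedly many exchanges along allowed jumps. Hence, with $f^x(\zeta)=f(\zeta^{x,x+1})$,
$$\nu_\rho(f(-\mathcal Lf))\ge c_0\sum_x\nu_\rho((f-f^x)^2)$$
for some $c_0>0$ independent of $\rho$. Exchanging $x$ and $x+1$ gives
$$\nu_\rho(Vf^2)=\tfrac12\sum_x\nu_\rho\big((\zeta(x)-\zeta(x+1))G_x(f-f^x)(f+f^x)\big).$$
Let $W=(4c_0)^{-1}\sum_x(\zeta(x)-\zeta(x+1))^2G_x^2$. By Young's inequality,
$$\nu_\rho\big(f(\mathcal L+\lambda V-\lambda^2W)f\big)\le0\qquad\text{for all real }\lambda.$$
The corresponding Feynman–Kac evolution is therefore a contraction in $L^2(\nu_\rho)$, and
$$E_{\nu_\rho}\exp\int_0^s(\lambda V-\lambda^2W)\,ds'\le1.\tag{2.5}$$
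(Apply the argument on a large ring and let its size grow; $V$ and $W$ are local.)

The law of $\zeta_0$ has a density with respect to $\nu_\rho$ whose second moment is
$$\prod_x\big(1+(\pi(x)-\rho)^2/\chi\big)\le e^{\mathcal H},\qquad \mathcal H:=5\delta^2R/\chi\ge\tau^{3\alpha}.$$
By (2.5) and the Schwarz inequality, the integral in (2.5), computed for our process $\zeta$, exceeds $2\mathcal H$ with probability at most $e^{-\mathcal H/2}$.

On the event of Step 1, $|G_x|\le Cw^{-1}(\delta\ell+m\sqrt\ell)$, and $G_x$ vanishes outside an interval of length $Cw$. That interval contains at most $C\chi w$ particles or at most $C\chi w$ holes. So it has at most $C\chi w$ bonds with $\zeta(x)\ne\zeta(x+1)$, and
$$\int_0^sW\,ds'\le\overline W:=C\tau\chi w^{-1}(\delta\ell+m\sqrt\ell)^2.$$
Taking $\lambda=\pm(\mathcal H/\overline W)^{1/2}$ gives $|\int_0^sV|\le3(\mathcal H\overline W)^{1/2}$ w.o.p. The factors $\chi$ cancel and $R/w=\tau^{\alpha/2}$, so this is the bound (2.4). $\square$

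**Lemma 2.5.** *If $h_0(y)\le\rho y+\kappa y^2$ for all $y$, then w.o.p.*
$$h_\tau(v\tau)\le-\rho^2\tau+8\tau^{3/8+2\alpha}.$$
*If $h_0(y)\ge\rho y-\kappa y^2$ for all $y$, then w.o.p. $h_\tau(v\tau)\ge-\rho^2\tau-8\tau^{3/8+2\alpha}$.*

**Proof:** Let $D_s(y)=h_s(vs+y)-\rho y+\rho^2s$. For the upper bound, consider the event
$$\mathcal E(R)=\{D_s(y)\le8\kappa R^2\text{ for all }s\le\tau,\ |y|\le R\}.$$
By (2.1), $\mathcal E(\tau^{11/10})$ holds w.o.p. We show that w.o.p. $\mathcal E(R)$ implies $\mathcal E(R/2)$, for $R$ in the range of Lemma 2.4. After $O(\log\tau)$ halvings we have $R<\tau^{3/4+\alpha}$, and the upper bound follows.

Take a barrier $\zeta$ with $h^\zeta_0(0)=\frac32\kappa R^2$ and marginals
$$\pi(x)=\rho+\delta\,\mathrm{sgn}(x)\,\mathbf 1\{|x|>R/2\},$$
truncated to $[0,1]$. Truncation occurs on at most one side. If it does not occur, reset $\pi(x)=\rho$ for $|x|>2R$. By Lemma 2.4, w.o.p.,
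$$h_s^\zeta(vs+y)-\rho y+\rho^2s=\tfrac32\kappa R^2+b(y)+o(\kappa R^2),\qquad s\le\tau,\ |y|\le R.$$
Here $b\ge0$, $b=0$ on $[-R/2,R/2]$, and $b(\pm R)=\delta R/2=8\kappa R^2$ on each untruncated side.

Thus $g=h-h^\zeta$ is nonpositive on $[-R,R]$ at time $0$. On $\mathcal E(R)$ it is also nonpositive on each untruncated lateral boundary. On a truncated side, $h_0^\zeta$ has slope $0$ (left side) or slope $1$ (right side). Since $h_0$ has slopes in $[0,1]$, the inequality $g_0\le0$ extends to that whole half-line. Lemma 2.3 now gives $D_s(y)\le2\kappa R^2$ for $|y|\le R/2$, which is $\mathcal E(R/2)$.

For the lower bound take $h_0^\zeta(0)=-\frac32\kappa R^2$, reverse the sign of the perturbation in $\pi$, and use $g=h^\zeta-h$. A truncated side now has slope $1$ on the left or slope $0$ on the right, and the argument is the same. $\square$

**Proof of Theorem 2.1.** Choose $\alpha$ with $4/9+2\alpha<\beta$. It suffices to treat one point $(x,t)$, and by (2.1) we may assume $t>T^{4/9}$. Rounding spatial origins to integers costs $O(1)$ each time.

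Put $s_0=t$, $\tau_i=s_i^{8/9}$ and $s_{i+1}=s_i-\tau_i$. Stop at the first $s_I\le T^{4/9}$. Each $\tau_i$ used is at least a fixed power of $T$, and
$$\frac1{4s_i}\le\frac1{4s_{i+1}}\le\tau_i^{-9/8}.$$
At most $CS^{1/9}$ of the $s_i$ lie in $[S,2S]$, so
$$\sum_{i<I}\tau_i^{3/8+2\alpha}\le CT^{4/9+2\alpha}.\tag{2.6}$$

For the upper bound take $x=0$. Put $M=Q_th_0(0)$ and $\Phi_s(y)=(s+y)^2/(4s)$, so that $h_0\le M+\Phi_t$. Suppose that $h_{t-s_i}\le M_i+\Phi_{s_i}$ on $\mathbb R$. For $\rho\in[0,1]$ and $v=1-2\rho$,
$$\Phi_s(-vs+y)=\rho^2s+\rho y+y^2/(4s).$$
Apply the Markov property and Lemma 2.5 at the point $-vs_i$, for a fine grid of values of $\rho$. W.o.p. this gives
$$h_{t-s_{i+1}}\le M_i+C\tau_i^{3/8+2\alpha}+\Phi_{s_{i+1}}\quad\text{on }[-s_{i+1},s_{i+1}].$$
The convex function $\Phi_{s_{i+1}}$ has slopes $0$ and $1$ at the two endpoints, so the inequality extends to $\mathbb R$. Iterate, and use (2.1) over the last $s_I$ units of time. By (2.6), $h_t(0)\le M+CT^{4/9+2\alpha}$.

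For the lower bound, place the origin at a maximizer $y$ in (1.3) and normalize $h_0(0)=0$. Then $Q_th_0(x)=\Psi_t(x)$, where $\Psi_s(y)=-(s-y)^2/(4s)$. By (2.1), $h_{s_I}\ge\Psi_{s_I}-CT^{4/9}$ on $[-s_I,s_I]$. This extends to $\mathbb R$ because $\Psi_{s_I}$ is concave with slopes $1$ and $0$ at the endpoints. We have
$$\Psi_s(vs+y)=-\rho^2s+\rho y-y^2/(4s).$$
So the second part of Lemma 2.5 carries the bound from time $s_{i+1}$ to time $s_i$, with loss $C\tau_i^{3/8+2\alpha}$. Summing with (2.6) completes the proof. $\square$

## §3. Proof of Theorems 1.1, 1.2 and 1.3.

We need two lemmas to reach the microscopic scale. Given $0\le\rho^-\le\rho^+\le1$, call a Lipschitz function a *$d$-front at $X$* if its derivative is within $d$ of $\rho^-$ to the left of $X$, and within $d$ of $\rho^+$ to the right.

**Lemma 3.1.** *Fix $A\ge4$ and let $s/2\le s'\le s$. Suppose that on $[X-As,X+As]$ the function $h_0$ is within $e$ of a $d$-front at $X$. Then, on $[X-(A-1)s,X+(A-1)s]$, the function $Q_{s'}h_0$ is a $(d+2\sqrt{e/s})$-front at a point $X'$ with $|X'-X|\le s'$. W.o.p. in $s$, $h_{s'}$ is within $(s/2)^{3/5}$ of it there.*

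**Proof:** The last assertion is Theorem 2.1. Let $U$ be the given front. Let $\rho(x)$ be a maximizer in (1.3) for $Q_{s'}h_0(x)$, and put $y(x)=x-(1-2\rho(x))s'$. Then $(Q_{s'}h_0)'=\rho(x)$ almost everywhere. Also $y(x)$ is nondecreasing, since the kernel in (1.3) has positive mixed derivative.

The number $\rho(x)$ maximizes $\rho\mapsto U(x-s'+2\rho s')-\rho^2s'$ up to an error $2e$. The derivative of this function is $2s'(U'-\rho)$.

Suppose $y(x)\le X$. If $\rho(x)=\rho^-+d+c$ with $c>0$, lowering $\rho$ by $c$ gains at least $s'c^2$. If $\rho(x)=\rho^--d-c$, raising $\rho$ by $c$ gains at least as much, because $U'\ge\rho^--d$ everywhere. Hence $|\rho(x)-\rho^-|\le d+\sqrt{2e/s'}$. Likewise $|\rho(x)-\rho^+|\le d+\sqrt{2e/s'}$ when $y(x)\ge X$. Take for $X'$ the point where $y(\cdot)$ passes $X$. $\square$

The next lemma is of the kind proved by Bahadoran and Mountford (2006). We derive it from the estimates above.

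**Lemma 3.2.** *Let $T\to\infty$. Suppose that the initial configurations, which may depend on $T$, satisfy $\sup_{|y|\le AT}|h_0(y)-\rho y|=o(T)$ for every $A$. Then the law of $\eta_T$ converges to $\nu_\rho$.*

**Proof:** Couple $\eta$ with a stationary process $\zeta$ of density $\rho+4\Delta\le1$, where $\Delta>0$. We show that $\eta_T\le\zeta_T$ on any fixed finite set, with probability tending to one. The symmetric comparison from below and $\Delta\to0$ then prove the lemma. If $\rho\in\{0,1\}$, only one comparison is needed.

Use the labels of Lemma 2.2, with a large fixed $L$. W.o.p., only the $O(T)$ labels starting within distance $O(T)$ can reach the finite set, and they remain within distance $O(T)$. It suffices to show that each positive label among them is removed by time $T$ w.o.p.

Put $S=T^{3/4}$ and divide $[T/2,T]$ into blocks of length $S+1$. Apply Lemma 3.1 with $\rho^-=\rho^+$ and $s=T$. W.o.p., at the start of every block, $h^\eta$ and $h^\zeta$ are within $o(S)$ of lines of slopes $\rho$ and $\rho+4\Delta$ on every interval of length $O(S)$ in the relevant region.

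Condition on such a start and reset the time to $0$. Let $Y_s$ be the position of the label, stopped when it is first exposed or removed. By Lemma 2.2(i), there is $A\ge4$, independent of $L$, such that $Y$ moves by at most $As/4$ in time $s$, w.o.p. in $s$.

Let $s_j=2^{-j}S$, and choose $J$ with $L\le s_J<2L$. Apply Lemma 3.1 to both processes at the successive times $S-s_j$, with center $Y_{S-s_j}$ and $s=s_j$. Take $s'=s_j/2$ for $j<J$, and $s'=s_J$ for $j=J$. Each window lies within the one supplied by the previous step, because $A/4+A/2\le A-1$. The slope errors add up to $o(1)+CL^{-1/5}$, and the failure probabilities to at most $C/L$.

Hence, for $L$ large, with probability at least $1/2$ the densities of $\eta_S$ and $\zeta_S$ in $[Y_S-L,Y_S+L]$ are within $\Delta$ of $\rho$ and $\rho+4\Delta$. That interval then contains a negative discrepancy, so the label has been exposed or removed by time $S$. By Lemma 2.2(ii), it is removed during the block with conditional probability at least $c(L)/2$. Since there are of order $T^{1/4}$ blocks, the claim follows. $\square$

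**Proof of Theorem 1.2.** By (1.4) and the invariance principle for bounded independent variables,
$$B_\varepsilon(y):=\varepsilon^{1/2}\big(h_0(y/\varepsilon)-\varepsilon^{-1}u_0(y)\big)$$
converges in law to $B$, locally uniformly. Realize the initial configurations so that this convergence is almost sure, and condition on them.

By Theorem 2.1 with $\beta<1/2$, we may replace the height in $H_\varepsilon$ by the Hopf–Lax evolution of $h_0$. Put $\rho_y=(t-r+y)/(2t)$. Expanding the kernel in (1.3) gives, in probability and locally uniformly in $(a,b)$,
$$H_\varepsilon(a,b)=\max_{|y-r|\le t+1}\Big\{\frac{u_0(y)-\rho_y^2t-Q_tu_0(r)}{\sqrt\varepsilon}+B_\varepsilon(y)+\rho_ya-\rho_y(1-\rho_y)b\Big\}+o(1).$$
The numerator is continuous and nonpositive, and it vanishes exactly when $\rho_y\in\mathcal R$. Thus $H_\varepsilon\to\Xi$ locally uniformly in probability.

Now let $a$ be a point where the maximizer $\rho^*=\rho^*(a)$ is unique. By compactness of $\mathcal R$,
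$$\Xi(a+a',b)=\Xi(a,0)+\rho^*a'-\rho^*(1-\rho^*)b+o(|a'|+|b|).$$
Choose $e_\varepsilon\to0$, with $e_\varepsilon\ge\varepsilon^{1/4}$, such that $|H_\varepsilon-\Xi|\le e_\varepsilon$ near $(a,0)$ with probability tending to one. Let $T=(e_\varepsilon/\varepsilon)^{1/2}$, and let $x_\varepsilon=r\varepsilon^{-1}+a\varepsilon^{-1/2}+O(1)$ be an integer. Seen from $x_\varepsilon$, the configuration at time $t/\varepsilon-T$ satisfies the hypothesis of Lemma 3.2 with density $\rho^*$, in probability. Therefore
$$E\big[f(\theta_{x_\varepsilon}\eta_{t/\varepsilon})\,\big|\,\eta_{t/\varepsilon-T}\big]\longrightarrow\nu_{\rho^*(a)}(f)\quad\text{in probability}.\tag{3.1}$$

For two distinct such points $a$ we may use the same $T=o(\varepsilon^{-1/2})$. Outside an event of vanishing probability, the two values of $f$ are determined by $\eta_{t/\varepsilon-T}$ and by arrows in disjoint regions of width $O(T)$. So the expectation of their product converges to the product of the limits. By dominated convergence,
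$$\int\Phi\,d\Lambda_\varepsilon\longrightarrow\int\Phi(a)\,\nu_{\rho^*(a)}(f)\,da$$
in $L^2$, for every continuous $\Phi$ with compact support. Integrating over the initial configurations completes the proof. $\square$

**Proof of Theorem 1.1.** By (3.1), it suffices to show that the maximizer is almost surely unique. Suppose that $\rho<\rho'$ are both maximizers.

If $\Gamma(y_\rho)=\Gamma(y_{\rho'})$, then $B(y_\rho)=B(y_{\rho'})$. This forces $a=0$, a case excluded by the hypothesis.

Otherwise there are rationals $\rho<q<q'<\rho'$ with $\Gamma(y_q)<\Gamma(y_{q'})$. The maxima over $\mathcal R\cap[0,q]$ and over $\mathcal R\cap[q',1]$ then coincide. For fixed $q,q'$, their difference is the nondegenerate Gaussian variable $B(y_{q'})-B(y_q)$ plus an independent variable. It vanishes with probability zero. $\square$

**Proof of Theorem 1.3.** We may assume that $L$ is large and $t>0$; for $t=0$, Hoeffding's inequality suffices. Put
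$$F(y)=h_t(y)-\tfrac12(\rho^-+\rho^+)y,\qquad c=\tfrac12(\rho^+-\rho^-),\qquad v=1-\rho^--\rho^+.$$
Consider the scales $s=2^{-j}t\ge L$, with $j\in\mathbb Z$. We claim that, with probability at least $1-CL^{-k}$, there are points $X(s)$ such that $|X(s)-X(s/2)|\le2s$ and
$$\big|F(X(s)+y)-F(X(s))-c|y|\big|\le Cs^{4/5},\qquad|y|\le6s.\tag{3.2}$$

For $s\ge t$, we have $|h_0-U_*|\le s^{3/5}$ on $[-8s,8s]$, w.o.p. in $s$. Also $Q_tU_*=U_*(\cdot-vt)+\text{const}$. So for $s>t$, Theorem 2.1 gives (3.2) with $X(s)=vt$.

For $s_j=2^{-j}t$ with $j\ge0$, iterate Lemma 3.1 with $A=8$ and $s'=s_j/2$, centering each step at the front given by the previous one. At time $t-s_j$ the height is then within $s_j^{3/5}$ of a $Cs_j^{-1/5}$-front at a point $Z_j$, on $[Z_j-8s_j,Z_j+8s_j]$. Here $Z_0=0$ and $|Z_{j+1}-Z_j|\le s_j/2$. One further application, with $s'=s_j$, gives (3.2) with $|X(s_j)-Z_j|\le s_j$. Summing the failure probabilities over the scales proves the claim.

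Apply (3.2) at scale $s$ to the point $X(s/2)$, and at scale $s/2$ to the point $X(s)$. Adding the two relations gives $|X(s)-X(s/2)|\le Cs^{4/5}$. If $X$ is the point attached to the smallest scale, it follows that
$$\big|F(X+y)-F(X)-c|y|\big|\le C(|y|\vee L)^{4/5}\quad\text{for all }y.$$
Hence $|X_t-X|\le CL^{4/5}$, and (1.7) follows.

For the last assertion, use Lemma 3.1 and Theorem 2.1 with $\beta<1/2$. With probability tending to one, $X_t\in[-7t,7t]$, and on this interval $F$ is within $t^\beta$ of a function that first decreases and then increases, with slopes bounded away from zero. By Theorem 1.2, in the scale $\sqrt t$ around $vt$, $F$ converges to $c|a-\mathcal X|$ plus a constant. The variable $\mathcal X$ is the Gaussian of Remark 3.3 for $n=1$ and $t=1$. Therefore $t^{-1/2}(X_t-vt)$ converges in law to $\mathcal X$. $\square$

**Remark 3.3.** In [FFV], $\varrho$ takes the values $\rho_0<\dots<\rho_n$, with jumps at $c_k=r-(1-\rho_{k-1}-\rho_k)t$. Then $\mathcal R=\{\rho_0,\dots,\rho_n\}$ and
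$$c_k-y_{\rho_{k-1}}=y_{\rho_k}-c_k=(\rho_k-\rho_{k-1})t.$$
The variables
$$\mathcal X_k=-\frac{B(y_{\rho_k})-B(y_{\rho_{k-1}})}{\rho_k-\rho_{k-1}}$$
are therefore independent centered Gaussians with variances
$$t\,\frac{\rho_{k-1}(1-\rho_{k-1})+\rho_k(1-\rho_k)}{\rho_k-\rho_{k-1}}.$$
The function $\partial_a\Xi$ is an entropy solution of (1.1) in the variables $(a,b)$. For very negative $b$ its shocks are at $\mathcal X_k+(1-\rho_{k-1}-\rho_k)b$. At $b=0$ they are thus at the points $(\mathcal Y_k)=\psi(\mathcal X_1,\dots,\mathcal X_n)$ of [FFV], and the limit in (1.6) is
$$\sum_{k=0}^n\nu_{\rho_k}\,P(\mathcal Y_k\le a<\mathcal Y_{k+1}),\qquad \mathcal Y_0=-\infty,\quad \mathcal Y_{n+1}=\infty.$$

**Remark 3.4.** Only the inequality $4/9<1/2$ matters for the limit laws. We do not expect $4/9$ to be the optimal exponent in Theorem 2.1. The KPZ prediction is $1/3$, and we have not proved it. Unbounded jumps are not covered either, because Lemma 2.2 uses the finite range.
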